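\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\newcommand{\Tr}{{\rm Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cF}{{\cal F}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\prf}{{\noindent {\rm \bf Proof}\, }}

\begin{document}

\title{Bent Contour Representation\\ for $P(\phi)_2$ on Complex Space-Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kontsevich and Segal proposed to define a quantum field theory as a holomorphic functor on cobordisms with \emph{allowable complex metrics}. We construct an interacting massive example: the $P(\phi)_2$ model, for every stable polynomial and every coupling, on every compact surface with a smooth allowable metric. Its amplitudes are trace class, holomorphic in the metric and reflection positive, and they obey the gluing law. The auxiliary non-degeneracy condition of Kontsevich and Segal is proved in full for real-analytic metrics. The main step is to apply, mode by mode, a nonlinear change of contour which, as in Rivasseau's loop vertex representation, treats small and large fields differently.
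\end{abstract}

\noindent MSC: 81T08, 81T20\\
\noindent Key words: Constructive field theory, Complex metrics, Segal axioms.

\section{Introduction}

Kontsevich and Segal \cite{KS} describe a quantum field theory by assigning a vector space to each closed hypersurface and a trace class operator to each cobordism. The operators must compose under gluing. They must also be holomorphic in the metric, which ranges over the domain of \emph{allowable} complex metrics (a related condition appears in \cite{LS}). This definition is attractive for several reasons:

\begin{itemize}
\item holomorphy plays the role of positivity of the energy, and it makes sense on space-times without symmetry,

\item Riemannian metrics lie inside the domain and Lorentzian metrics on its boundary, which gives a meaning to Wick rotation on curved space-times,

\item the same domain has been proposed as a selection rule for complex saddle points in quantum gravity \cite{Wi}.
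\end{itemize}

The domain is read off from free actions. Whether any interacting massive theory extends to it has, to our knowledge, remained open. The closest results concern \emph{Riemannian} metrics. Pickrell \cite{Pi} and Lin \cite{Lin} proved the gluing axioms for $P(\phi)_2$, and Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV} proved them for Liouville theory. On a flat cylinder the spectrum condition \cite{HO} gives a continuation to constant complex lapse and shift. Continuations in the coupling constant are also known \cite{EMS,RW}. None of these results covers a complex kinetic term which varies from point to point.

The difficulty is that the two parts of the action require different contours. On real fields the interaction is stable, but a Gaussian with a complex kinetic term is not a measure: as in Cameron's theorem \cite{Ca}, its finite dimensional marginals have unbounded total variation. A linear rotation of the contour makes the Gaussian a probability measure, but in general it destroys the stability of the interaction.

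Rivasseau's loop vertex representation (LVR) \cite{Ri} resolves a conflict of this kind in dimension zero. Integrating out one marked field per vertex replaces the field by a nonlinear function of a positive Gaussian variable. It also produces a Jacobian, whose logarithm is the loop vertex (see \cite{KRS} for this reading). The resulting contour follows the Gaussian at small fields and the interaction at large fields. In \cite{Ri} this serves to resum perturbation theory; complex metrics are not considered there.

The present note uses a piecewise linear contour with the same two regimes, in infinitely many variables. We expand the imaginary part of the covariance in localized modes, and bend the contour of each mode beyond a threshold which grows slowly with its frequency. Almost surely only finitely many modes reach their threshold, so the product of the Jacobians is integrable. At the same time the imaginary part of the field obeys a \emph{deterministic} bound, so Nelson's stability argument applies (Theorem \ref{thmV}). Used on the double of a surface, this yields the Kontsevich--Segal functor of $P(\phi)_2$ (Theorem \ref{thmKS}). Neither the coupling nor the imaginary part of the metric has to be small.

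One point is left open. Kontsevich and Segal also impose a non-degeneracy condition on thin cylinders. Theorem \ref{thmND} proves it for real-analytic metrics, and proves half of it for smooth ones. The other half is a backward uniqueness property, which we do not prove for smooth non-analytic metrics.

\section{Bent Contour Representation}

For a smooth complex metric $g$ in two dimensions write, in local coordinates,
\[
\omega=\sqrt{\det g},\qquad A=\omega g^{-1},\qquad\text{so that }\det A=1 .
\]
The metric is \emph{allowable} \cite{KS} if the root can be chosen with $\Re\omega>0$ and $\Re A$ positive definite. Then $g(v,v)=\omega A^{-1}(v,v)$ avoids $(-\infty,0]$ for real $v\neq0$, so it has a principal logarithm.

A \emph{surface} $M$ is compact and oriented, possibly disconnected and possibly with boundary. It carries the germ of an allowable metric on an open surface containing it. A quantity is \emph{holomorphic in $g$} if it is holomorphic along every finite dimensional holomorphic family of such metrics. Distances, areas and norms refer to an auxiliary Riemannian metric. Constants $K$ do not depend on the ultraviolet cutoff, and stay bounded when $g$ ranges over a $C^\infty$-compact set of allowable metrics.

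Fix $m>0$ and a real polynomial $P$ of degree $2p\ge2$ with positive leading coefficient. The formal weight of the model is $\exp(-\frac12Q_M(\phi,\phi)-\int_M\wick{P(\phi)}\,\omega)$, where
\[
Q_M(u,v)=\int_M \bigl(A\nabla u\cdot\nabla v+m^2\omega\, uv\bigr)\,d^2x .
\]

A \emph{source} is a smooth real density with compact support in the interior of $M$. Fix a finite atlas and a large constant $K_0$. A \emph{cutoff} of small scale $\epsilon$ consists of
\begin{itemize}
\item finitely many disjoint Borel cells $b$, of positive area and diameter at most $\epsilon$, which cover $M$ up to an area $K_0\epsilon$,
\item for each cell a source $\rho_b\ge0$ of mass one, supported within distance $\epsilon$ of $b$, with $\|\rho_b\|_{C^k}\le K_0\epsilon^{-2-k}$ for $0\le k\le3$.
\end{itemize}
With the notation $\wick{f(t)}_c=e^{-c\partial_t^2/2}f(t)$, the cutoff interaction is
\begin{equation}\label{defV}
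V_\epsilon(\phi)=\sum_b\Bigl(\int_b\omega\Bigr)\wick{P(\phi(\rho_b))}_{c_b},\qquad
c_b=\iint\rho_b(x)\rho_b(y)\,\Gamma_y(x),
\end{equation}
where $\Gamma_y(x)=-\frac1{4\pi}\log g_y(x-y,x-y)$ in a chart of the atlas. The counterterms are thus local and holomorphic in $g$.

We shall work on the \emph{double} $\tilde M$. It consists of $(M,g)$ and $(M,\bar g)$ glued along $\partial M$, which we call the seam. Its coefficients are smooth on each half and may jump across the seam. Let $\cH$ be the real space $H^1(\tilde M)$, and let $\cH'$ be its dual. The form $Q=Q_{\tilde M}$ has coercive real part, so it has a bounded symmetric inverse $C$ on the complexified spaces. For real $J\in\cH'$ and $u=CJ$ we have
\begin{equation}\label{coer}
\Re C(J,J)=\Re Q(u,\bar u)\ge K^{-1}\|J\|_{\cH'}^2 .
\end{equation}
Sources on $\tilde M$ are sums of sources on the two halves. Our aim is to represent the Gaussian of covariance $C$ by an absolutely convergent integral.

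\subsection{One mode}

Let $T_p$ be the Fuss--Catalan function, defined by $T_p=1+zT_p^p$. In the variable $t=\bar\phi\phi$ the LVR of \cite{Ri} reads
\[
\int_0^\infty e^{-t-\lambda t^p}dt=\int_0^\infty e^{-s}e^{S_p}ds,\qquad t=sT_p(-\lambda s^{p-1}),\quad e^{S_p}=\frac{dt}{ds}.
\]
Here $T_p$ sums the trees and $S_p$ the loops created by the marked fields. For complex $\lambda$ the curve $t(s)$ starts in the direction where the Gaussian is positive and ends in a direction where $\lambda t^p$ is positive.

We need a curve with the same two regimes which can turn the field by any angle below $\pi/4$. It should also be straight near the origin, so that infinitely many Jacobians can be multiplied. We therefore use a broken line. Given a variance $z=\tau\pm i$ with $\tau>0$ and a threshold $R>0$, put
\[
\sigma=\sqrt{\bar z/\tau},\qquad \eta(x)={\rm sgn}(x)(|x|-R)_+,\qquad \gamma(x)=x+(\sigma-1)\eta(x),
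\]
and define the weight $W(x)=\gamma'(x)\,e^{(x^2-\gamma(x)^2)/2}$. Since $|\arg\sigma|<\pi/4$, Cauchy's theorem gives, for a standard real Gaussian variable $\xi$,
\begin{equation}\label{one}
\E\bigl[W(\xi)\,e^{it\sqrt z\,\gamma(\xi)}\bigr]=e^{-zt^2/2}.
\end{equation}
We have $\Re\sigma^2=1$ and $\Re\sigma\ge1$, hence $\Re\gamma(x)^2\ge x^2$. Also $\sqrt z\,\sigma$ is real and $|\Im\sqrt z|\le1$. Therefore
\begin{equation}\label{onebound}
W=1\ \text{ on }(-R,R),\qquad |W|\le|\sigma|,\qquad |\Im(\sqrt z\,\gamma)|\le R .
\end{equation}

\subsection{All modes}

\begin{lemma}\label{lemdec}
There are $\tau\in[K^{-1},1]$, numbers $z_k=\tau\pm i$, real functions $\psi_k\in\cH$ and a bounded real form $C_0\ge0$ on $\cH'$ such that
\begin{equation}\label{dec}
C(J,J)=C_0(J,J)+\sum_kz_kJ(\psi_k)^2,\qquad \sum_kJ(\psi_k)^2\le K\|J\|^2_{\cH'} .
\end{equation}
Each $k$ has a level $j(k)\ge0$, at most $K4^j$ indices have level $j$, and for every source $J$ and every $r\in(1,2]$
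\begin{equation}\label{level}
\sum_{j(k)=j}|J(\psi_k)|\le K_r\min\bigl(\|J\|_{L^r},\,2^{-j}\|J\|_{C^3}\bigr).
\end{equation}
\end{lemma}

\prf We first build an expansion adapted to the seam. Cover $\tilde M$ by finitely many charts in which the seam has equation $x_2=0$. Choose smooth real functions $\chi$ supported in these charts with $\sum\chi^2=1$. For $u\in\cH$ split $v=\chi u$ into its odd and even parts $v_-$, $v_+$ with respect to $x_2$. Let $v_*$ equal $v_+$ for $x_2\ge0$, and $3v_+(x_1,-x_2)-2v_+(x_1,-2x_2)$ for $x_2<0$. Then
\[
v(x_1,x_2)=v_-(x_1,x_2)+v_*(x_1,|x_2|).
\]
The maps $u\mapsto v_-,v_*$ are bounded into $H^1(\mathbb R^2)$, with supports in a fixed ball. If $u$ is smooth on each closed half of $\tilde M$, then $v_-$ and $v_*$ are smooth on each closed half plane and $C^1$ across $x_2=0$.

Take an orthonormal basis of $L^2(\mathbb R^2)$ made of real compactly supported $C^3$ wavelets $e$, with the scaling functions placed at level $0$ \cite{Da,Me}. The elements of level $j$ are bounded by $K2^j$ and live on squares of side $K2^{-j}$ with bounded overlap. For $j\ge1$ they are orthogonal to polynomials of degree at most two. The sum $\sum_e4^{j(e)}\langle v,e\rangle^2$ is equivalent to $\|v\|^2_{H^1}$. To each $\chi$ and each $e$ of level $j$ attach two pairs $(f_\alpha,\ell_\alpha(u))$ of that level:
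\[
\bigl(2^{-j}\chi e,\ 2^j\langle v_-,e\rangle\bigr),\qquad
\bigl(2^{-j}\chi\, e(x_1,|x_2|),\ 2^j\langle v_*,e\rangle\bigr).
\]
After discarding those with $\ell_\alpha=0$, at most $K4^j$ remain at level $j$. The norm equivalence gives
\begin{equation}\label{frame}
u=\sum_\alpha\ell_\alpha(u)f_\alpha,\quad \sum_\alpha\ell_\alpha(u)^2\le K\|u\|_\cH^2,\quad \sum_\alpha J(f_\alpha)^2\le K\|J\|_{\cH'}^2 .
\end{equation}

Let $u\in\cH$ be smooth on each half, and take its higher norms on the halves. For $j\ge1$, subtracting an affine function bounds $|\ell_\alpha(u)|$ by $K$ times the $L^1$ norm of $\nabla^2v_-$ or $\nabla^2v_*$ on the square of $e$. This is at most $K4^{-j}\|u\|_{C^3}$ for the $O(2^j)$ squares which meet $x_2=0$. On the other squares, subtracting a quadratic polynomial gives $K8^{-j}\|u\|_{C^3}$. Similarly, for a source $J$, the vanishing mean of $e$ gives $|J(f_\alpha)|\le K8^{-j}\|J\|_{C^1}$. Finally $\sum_{j(\alpha)=j}|f_\alpha|\le K$ pointwise. Level $0$ has boundedly many terms, so for all $j$
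\begin{equation}\label{lev2}
\begin{aligned}
\sum_{j(\alpha)=j}|\ell_\alpha(u)|&\le K\min\bigl(\|u\|_{W^{2,1}},2^{-j}\|u\|_{C^3}\bigr),\\
\sum_{j(\alpha)=j}|J(f_\alpha)|&\le K\min\bigl(\|J\|_{L^1},2^{-j}\|J\|_{C^1}\bigr).
\end{aligned}
\end{equation}

The two halves of $CJ$ solve a strongly elliptic system on $M$ with smooth coefficients. On $\partial M$ their values agree and their conormal derivatives add up to zero. These boundary conditions are complementing, because the form is coercive. The estimates of Agmon, Douglis and Nirenberg \cite{ADN} therefore give a gain of two derivatives up to the boundary, in every $L^r$ Sobolev space with $1<r<\infty$. Their lower order term is controlled by $\|CJ\|_\cH\le K_r\|J\|_{L^r}$. Thus $CJ$ is smooth on each half and
\begin{equation}\label{reg}
\|CJ\|_{W^{2,1}}\le K_r\|J\|_{L^r},\qquad \|CJ\|_{C^3}\le K\|CJ\|_{H^5}\le K\|J\|_{C^3}.
\end{equation}

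Now let $C_1=\Im C$ and $\psi_{\alpha,\pm}=\frac12(f_\alpha\pm C_1\ell_\alpha)$. By symmetry $J(C_1\ell_\alpha)=\ell_\alpha(C_1J)$, so \eqref{frame} yields
\[
C_1(J,J)=\sum_\alpha\ell_\alpha(C_1J)\,J(f_\alpha)=\sum_\alpha\bigl[J(\psi_{\alpha,+})^2-J(\psi_{\alpha,-})^2\bigr].
\]
The inequality in \eqref{dec} follows from \eqref{frame}, and \eqref{level} from \eqref{lev2} and \eqref{reg}. Put $z_{\alpha,\pm}=\tau\pm i$ and $C_0=\Re C-\tau\sum_k\psi_k\otimes\psi_k$. By \eqref{coer}, $C_0\ge0$ for $\tau$ small. \qed

\medskip
Let $\phi_0$ be a centered real Gaussian field of covariance $C_0$, and let the $\xi_k$ be standard Gaussian variables, all independent. Bend mode $k$ at the threshold $R_k=j(k)+1$, and define
\[
\Phi(J)=\phi_0(J)+\sum_k\sqrt{z_k}\,\gamma_k(\xi_k)J(\psi_k),\qquad W=\prod_kW_k(\xi_k).
\]
We have $\sum_ke^{-R_k^2/2}\le K$. Hence the number $n_*$ of modes with $|\xi_k|\ge R_k$ has all exponential moments. By \eqref{onebound}, $|W|\le|\sigma|^{n_*}$, and for every source
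\begin{equation}\label{two}
\|W\|_2\le K,\qquad |\Im\Phi(J)|\le[J]:=\sum_kR_k|J(\psi_k)| .
\end{equation}
Here $\|\cdot\|_q$ is the $L^q$ norm on the probability space. The deterministic seminorm $[J]$ is finite by \eqref{level}. Multiply \eqref{one} over finitely many modes and use dominated convergence, with majorant $|\sigma|^{n_*}e^{[J]}$. The result is
\begin{equation}\label{lvr}
e^{-\frac12C(J,J)}=\E\bigl[W\,e^{i\Phi(J)}\bigr].
\end{equation}
This is the bent contour representation of the free field with complex metric.

\section{Properties of $\Phi$ and $V_\epsilon$}

Nelson's argument \cite{Si} needs two facts. The cutoff interaction must converge at a power rate, and its lower bound must deteriorate more slowly than any power. Both hold for the bent field. Choose $\theta>0$ with $|\arg\omega|+2\theta\le\pi/2$ on $M$.

\begin{theorem}\label{thmV}
There is $\delta>0$ such that, for any two cutoffs of scales $\epsilon'\le\epsilon$ and any $q\ge2$,
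\begin{equation}\label{cauchy}
\|V_\epsilon(\Phi)-V_{\epsilon'}(\Phi)\|_q\le Kq^p\epsilon^\delta .
\end{equation}
Let $V(\Phi)$ be the limit. For $|\arg\lambda|\le\theta$ and every $q<\infty$, $e^{-\lambda V_\epsilon(\Phi)}$ converges to $e^{-\lambda V(\Phi)}$ in $L^q$. Its $L^q$ norm is bounded uniformly in $\epsilon$ and for bounded $\lambda$. The same holds on the second half of $\tilde M$, with $\bar g$ in place of $g$.
\end{theorem}

\prf The two halves play the same role, so we treat the first. We begin with two lemmas. The first says that bending preserves the Gaussian bounds on Wick polynomials.

\begin{lemma}\label{lemhyp}
Let $n\le2p$ and let $T=\sum_ba_bJ_b^{\otimes n}$ be a finite sum, with sources $J_b$ and complex $a_b$. For $q\ge2$
\[
\Bigl\|\sum_ba_b\wick{\Phi(J_b)^n}_{C(J_b,J_b)}\Bigr\|_q\le Kq^{n/2}\|T\|_{\cH'^{\otimes n}} .
\]
\end{lemma}

\prf Write $\Phi(J)=\Phi_0(J)+J(h)$, where $\Phi_0$ is the field with $\xi_k$ in place of $\gamma_k(\xi_k)$, and
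\[
h=\sum_k\sqrt{z_k}(\sigma_k-1)\eta_k(\xi_k)\psi_k .
\]
By \eqref{dec} and duality, $\|h\|_\cH^2\le K\sum\eta_k^2$. Also $\E e^{\eta_k^2/4}\le1+2e^{-R_k^2/2}$. Hence $\E e^{\|h\|_\cH^2/K}\le K$, and the $L^q$ norm of $\|h\|_\cH$ is at most $K\sqrt q$.

The map $J\mapsto\Phi_0(J)$ is bounded from $\cH'$ to the complexified first Wiener chaos, and $\E\Phi_0(J)^2=C(J,J)$. So $\wick{\Phi_0(J)^l}_{C(J,J)}$ is the $l$-th Wick power of $\Phi_0(J)$. By the binomial formula the sum in the lemma equals
\[
\sum_{l=0}^n\binom nl X_l\bigl(h^{\otimes(n-l)}\bigr),\qquad X_l=\sum_ba_b\wick{\Phi_0(J_b)^l}_{C(J_b,J_b)}\,J_b^{\otimes(n-l)} .
\]
The Hilbert space valued variable $X_l$ lies in the $l$-th chaos, and the Wiener isometry gives $\E\|X_l\|^2\le K\|T\|^2$. On the $l$-th chaos, hypercontractivity bounds the $L^q$ norm by $(q-1)^{l/2}$ times the $L^2$ norm \cite{Si}. Minkowski's inequality extends this to Hilbert space values. We conclude by H\"older's inequality. \qed

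\medskip
The second lemma compares the local counterterm with the true variance. Put $w_\epsilon(x)=C(\rho_b,\rho_b)-c_b$ for $x\in b$, and $w_\epsilon=0$ outside the cells.

\begin{lemma}\label{lemwick}
There is a function $w$ such that, for each $q<\infty$, $\|w\|_{L^q(M)}\le K_q$ and $\|w_\epsilon-w\|_{L^q(M)}\le K_q\epsilon^{\delta_q}$ for some $\delta_q>0$.
\end{lemma}

\prf Let $d=d(y)$ be the smaller of ${\rm dist}(y,\partial M)$ and a small constant. For a constant matrix $A$ with $\Re A>0$, the operator $-{\rm div}A\nabla$ has the fundamental solution $-(4\pi\sqrt{\det A})^{-1}\log A^{-1}(x,x)$, where $\Re\sqrt{\det A}>0$. This follows from the real case by analytic continuation. As $\det A(y)=1$, $\Gamma_y$ is a fundamental solution for the frozen matrix $A(y)$.

Let $\chi$ be a smooth bump equal to $1$ within distance $d/4$ of $y$ and supported within distance $d/2$. Then
\[
(-{\rm div}A\nabla+m^2\omega)(\chi\Gamma_y)=\delta_y+{\rm div}X+Y,\qquad X=-(A-A(y))\nabla(\chi\Gamma_y),
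\]
and $X$, $Y$ have $L^4$ norms at most $Kd^{-3}$. The kernel of $C$ is $C(\cdot,y)=\chi\Gamma_y+r_y$, with $r_y=-C({\rm div}X+Y)$. We have $\|r_y\|_\cH\le Kd^{-3}$. The interior $W^{1,4}$ estimate and Morrey's inequality bound the $C^{1/2}$ norm of $r_y$ within distance $d/4$ of $y$ by $Kd^{-N}$, for a fixed $N\ge1$. With $w(y)=r_y(y)$ we obtain
\[
C(x,y)=\Gamma_y(x)+w(y)+O\bigl(d^{-N}|x-y|^{1/2}\bigr),\qquad |x-y|\le d/K .
\]
Changing the chart, or exchanging $x$ and $y$, changes $\Gamma_y(x)$ by $O(|x-y|)$. So $w$ is independent of the chart, and the symmetry of $C$ gives $|w(x)-w(y)|\le Kd^{-N}|x-y|^{1/2}$. Consequently
\[
|C(\rho_b,\rho_b)-c_b-w(y)|\le Kd^{-N}\epsilon^{1/2}\qquad\text{for }y\in b,\ \epsilon\le d/K .
\]
For every cell, both $|c_b|$ and $|C(\rho_b,\rho_b)|\le K\|\rho_b\|^2_{\cH'}$ are at most $K|\log\epsilon|$. Using a single cell of scale $d^{2N}/K$ at $y$, we deduce $|w(y)|\le K|\log d|$. On the covered part of $\{d\ge\epsilon^{1/(4N)}\}$ we have $|w_\epsilon-w|\le K\epsilon^{1/4}$. The rest of $M$ has area at most $K\epsilon^{1/(4N)}$, and there the two logarithmic bounds apply. \qed

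\medskip
We can now prove \eqref{cauchy}. Write $e^{w\partial_t^2/2}P(t)=\sum_np_n(w)t^n$, and let $b(x)$ be the cell containing $x$. Then $V_\epsilon(\Phi)$ is the sum over $n\le2p$ of the expressions in Lemma \ref{lemhyp}, with tensors
\[
T_\epsilon=\int a_\epsilon(x)\,\rho_{b(x)}^{\otimes n}\,d^2x .
\]
Here $a_\epsilon=\omega\,p_n(w_\epsilon)$ on the cells and $a_\epsilon=0$ elsewhere. By Lemma \ref{lemwick}, $a_\epsilon$ tends to $a=\omega\,p_n(w)$ in $L^2(M)$ at a power rate.

The scalar product of $\cH'$ is given by the Green function $G$ of $1-\Delta$ for a smooth Riemannian metric on $\tilde M$. At distance $s$ it obeys $|G|\le K(1+|\log s|)$ and $|\nabla G|\le K/s$. Hence, for two cutoffs of scales at most $\epsilon$, the smeared kernel $G(\rho_{b(x)},\rho_{b'(y)})$ is bounded by $K(1+|\log{\rm dist}(x,y)|)$. It differs from $G(x,y)$ by at most $K\epsilon^{1/2}$ when ${\rm dist}(x,y)\ge\epsilon^{1/2}$. Each scalar product among $T_\epsilon$ and $T_{\epsilon'}$ therefore equals
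\[
\iint a(x)\overline{a(y)}\,G(x,y)^n+O(\epsilon^{2\delta})
\]
for some $\delta>0$. So $\|T_\epsilon-T_{\epsilon'}\|\le K\epsilon^\delta$, and Lemma \ref{lemhyp} gives \eqref{cauchy}.

We turn to stability. By \eqref{level},
\[
[\rho_b]\le K_r\sum_{j\ge0}(j+1)\min\bigl(\epsilon^{-2+2/r},2^{-j}\epsilon^{-5}\bigr)\le K_r\epsilon^{-2+2/r}|\log\epsilon|^2 .
\]
Put $\beta=\delta/(2p)$ and $L=\epsilon^{-\beta/(2p)}$, and take $r$ close to $1$. By \eqref{two}, $\Phi(\rho_b)=t+O(L)$ with $t$ real. Also $|c_b|\le KL^2$. Hence $\wick{P(\Phi(\rho_b))}_{c_b}$ is a fixed positive multiple of $t^{2p}$, up to an error $K\sum_{i<2p}|t|^iL^{2p-i}$. Since $\Re(\lambda\int_b\omega)\ge|\lambda|\,{\rm area}(b)/K$, Young's inequality gives the deterministic bound
\begin{equation}\label{stab}
\Re\,\lambda V_\epsilon(\Phi)\ge-K|\lambda|\epsilon^{-\beta}.
\end{equation}

Let $\lambda$ be bounded and let $s$ be small. If $\epsilon\ge s$, then $\Re\,\lambda V_\epsilon\ge-Ks^{-\beta}$ by \eqref{stab}. If $\epsilon<s$, the same holds unless $|V_\epsilon-V_s|>1$, where $V_s$ comes from any cutoff of scale $s$. By \eqref{cauchy} and Markov's inequality, with $q$ a small multiple of $s^{-\delta/p}$, this event has probability at most $\exp(-s^{-2\beta}/K)$. Thus $\Re\,\lambda V_\epsilon<-t$ has probability at most $Ke^{-t^2/K}$, uniformly in $\epsilon$. This bounds $e^{-\lambda V_\epsilon}$ in every $L^q$. It converges in probability, hence in every $L^q$, and Theorem \ref{thmV} is proved. \qed

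\section{Boundary Representation}

We now attach states to boundaries. Let $\Sigma$ be a closed curve whose components are parametrized by $S^1$. On $H^{1/2}(\Sigma)$ consider the form $D_0(\varphi,\varphi)=\int\varphi\sqrt{1-\partial^2}\,\varphi$. Let $\mu_\Sigma$ be the real Gaussian measure of covariance $(2D_0)^{-1}$, and put
\[
E_\Sigma=L^2(\mu_\Sigma),\qquad E_\emptyset=\mathbb C .
\]
Disjoint unions give Hilbert tensor products.

Suppose that a complex symmetric form $B$ has coercive real part and that $B-2D_0$ is trace class on $H^{1/2}$. For a bounded complex functional $\ell$, finite dimensional approximation gives
\begin{equation}\label{gauss}
\int e^{-\frac12(B-2D_0)(\varphi,\varphi)+\ell(\varphi)}d\mu_\Sigma=\det(B/2D_0)^{-1/2}\,e^{\frac12B^{-1}(\ell,\ell)} .
\end{equation}
The determinant is a Fredholm determinant, and its logarithm is continued from real forms.

For $\varphi\in H^{1/2}(\partial M)$ let $H\varphi$ be the critical point of $Q_M$ with boundary value $\varphi$. Let $D_M(\varphi,\varphi)=Q_M(H\varphi,H\varphi)$ be the Dirichlet-to-Neumann form. For real $\varphi$ it equals $Q_M(H\varphi,\overline{H\varphi})$, so its real part is coercive. The next lemma concerns the free field only and is proved in the Appendix. Its first part is the reason why $E_\Sigma$ need not depend on the metric.

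\begin{lemma}\label{lemfree}
(i) $D_M-D_0$ is trace class on $H^{1/2}(\partial M)$, and is holomorphic in $g$ in trace norm.

(ii) There are numbers $\Lambda(M)$ and $\kappa(\Sigma)$, the latter depending only on the germ of $g$ along the parametrized curve $\Sigma$, with the following property. If $M=M_1\cup_\Sigma M_2$ and $B$ is the sum of the $\Sigma\times\Sigma$ blocks of $D_{M_1}$ and $D_{M_2}$, then
\begin{equation}\label{bfk}
\log\det(B/2D_0)=\Lambda(M)-\Lambda(M_1)-\Lambda(M_2)+\kappa(\Sigma).
\end{equation}
Both numbers are holomorphic in $g$, invariant under isometries and additive under disjoint unions. They are conjugated when $g$ is.
\end{lemma}

Let $C_D$ be the inverse of $Q_M$ on $H^1_0(M)$. For real $J\in H^1(M)'$ define the free amplitude as the following function of $\varphi$:
\[
Z^0_M(J)=\exp\Bigl[-\tfrac12\Lambda(M)+\tfrac14\kappa(\partial M)-\tfrac12(D_M-D_0)(\varphi,\varphi)+iJ(H\varphi)-\tfrac12C_D(J,J)\Bigr].
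\]
By \eqref{gauss} it lies in $E_{\partial M}$, is locally bounded in $g$, and has holomorphic pairings with exponentials. So it is holomorphic in $g$.

The parametrization plays no role. Another one gives a form $D_0'$, and $D_0-D_0'$ is trace class by Lemma \ref{lemfree}(i). The two state spaces are identified unitarily by multiplication with
\[
(d\mu/d\mu')^{1/2}=\det(D_0/D_0')^{1/4}e^{-\frac12(D_0-D_0')(\varphi,\varphi)} .
\]
By \eqref{bfk}, $\kappa'=\kappa+\log\det(D_0/D_0')$, so this map identifies the two amplitudes.

The quantity $-\frac12D_M(\varphi,\varphi)+iJ(H\varphi)-\frac12C_D(J,J)$ is the critical value of $-\frac12Q_M(u,u)+iJ(u)$ among functions with boundary value $\varphi$. Critical values can be computed in stages. Hence \eqref{gauss} and \eqref{bfk} give, for $M=M_1\cup_\Sigma M_2$,
\begin{equation}\label{glue0}
\int Z^0_{M_1}(J_1)Z^0_{M_2}(J_2)\,d\mu_\Sigma=Z^0_M(J_1+J_2).
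\end{equation}
This is first obtained for data in $H^{1/2}(\partial M)$. Both sides are exponentials of quadratic polynomials with trace class quadratic part, so Fourier truncation extends it to $\mu_{\partial M}$-almost all data.

The same computation on the double, with $J$ on the first half and $J'$ on the second, gives
\begin{equation}\label{double}
\int Z^0_M(J)\,\overline{Z^0_M(-J')}\,d\mu_{\partial M}=\|Z^0_M(0)\|^2\,e^{-\frac12C(J\oplus J',J\oplus J')} .
\end{equation}
In particular $J\mapsto Z_M^0(J)$ is continuous, and it is bounded by \eqref{coer}.

Let $\cF$ be the algebra of functionals $F(\phi)=\int e^{i\phi(J)}d\nu(J)$, where $\nu$ is a complex measure on a finite dimensional space of sources in $M$ and $|\nu|$ has all exponential moments. Put
\[
Z^0_M[F]=\int Z^0_M(J)\,d\nu(J).
\]
This is the free functional integral of $F$, defined without any deformation of contour. For $\lambda\ne0$ with $|\arg\lambda|\le\theta$ we have $e^{-\lambda V_\epsilon}\in\cF$. Indeed each cell contributes an entire function of $\phi(\rho_b)$ which decays rapidly in every horizontal strip, so its Fourier transform decays faster than any exponential.

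Let $\Phi^*$ be the complex conjugate of the field $\Phi$ on the second half, viewed as a field on $M$. Insert \eqref{lvr} in \eqref{double} and integrate over the sources. Fubini's theorem applies by \eqref{two}, and we obtain
\begin{equation}\label{key}
\|Z^0_M[F]\|^2=\|Z^0_M(0)\|^2\;\E\bigl[WF(\Phi)\overline{F(\Phi^*)}\bigr]\le K\|F(\Phi)\|_4\|F(\Phi^*)\|_4 .
\end{equation}
An oscillatory functional integral is thus bounded by norms for a positive measure.

\section{Kontsevich--Segal Functor}

\begin{theorem}\label{thmKS}
Let $m>0$ and let $P$ be a real polynomial of even degree at least two with positive leading coefficient. For every surface $M$ with a smooth allowable metric and every source $J$, the limit
\[
Z_M(J)=\lim_{\epsilon\to0}Z^0_M\bigl[e^{i\phi(J)-V_\epsilon(\phi)}\bigr]
\]
exists in $E_{\partial M}$ and does not depend on the cutoffs. It has the following properties.
\begin{enumerate}
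\item It is holomorphic in $g$ and invariant under isometries.
\item If $M=M_1\cup_\Sigma M_2$, with $\Sigma$ possibly empty, and $J_i$ is a source in $M_i$, then
\[
Z_M(J_1+J_2)=\int Z_{M_1}(J_1)Z_{M_2}(J_2)\,d\mu_\Sigma .
\]
\item If $M$ is a cobordism from $\Sigma_0$ to $\Sigma_1$, then $Z_M(0)$ is the kernel of a trace class operator $U_M:E_{\Sigma_0}\to E_{\Sigma_1}$, and $U_{M_2\circ M_1}=U_{M_2}U_{M_1}$. If the germs at the two ends agree, $\Tr\,U_M$ is the partition function of the closed surface obtained by gluing them.
\item If $M^*$ is the reversed cobordism with metric $\bar g$, then $U_{M^*}=U_M^*$.
\item If $M$ is closed and $g$ is Riemannian, then $Z_M(J)/Z_M(0)$ is the characteristic functional of the usual $P(\phi)_2$ measure with local Wick ordering.
\end{enumerate}
\end{theorem}

\prf Let $F_\epsilon=e^{i\phi(J)-V_\epsilon}$. The factor $e^{i\Phi(J)}$ is bounded by \eqref{two}, so $F_\epsilon(\Phi)$ converges in $L^4$ by Theorem \ref{thmV}. The conjugate of $V_\epsilon(\Phi^*)$ is the interaction on the second half of $\tilde M$, so $F_\epsilon(\Phi^*)$ converges too. Applying \eqref{key} to $F_\epsilon-F_{\epsilon'}$ shows that the limit exists. The cutoffs compared in \eqref{cauchy} are arbitrary. Two choices of atlas, auxiliary metric and $K_0$ are covered by a common larger choice, after rescaling $\epsilon$. So the limit is independent of all choices, and in particular invariant under isometries.

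At fixed cutoff, the measure $\nu$ of $F_\epsilon$ depends on $g$ through the finitely many numbers $\int_b\omega$ and $c_b$. It does so holomorphically in total variation norm. The vector $Z^0_M(J)$ is holomorphic in $g$, and locally bounded uniformly in $J$. Hence $Z^0_M[F_\epsilon]$ is holomorphic. By \eqref{key} and Theorem \ref{thmV} it is locally bounded uniformly in $\epsilon$, so Vitali's theorem proves 1.

The union of cutoffs for $M_1$ and $M_2$ is a cutoff for $M$, and the interactions \eqref{defV} add. Integrating \eqref{glue0} over the sources gives 2 at finite cutoff. Integration over $\mu_\Sigma$ is a continuous bilinear map of the $L^2$ kernels, so 2 passes to the limit.

An $L^2$ kernel defines a Hilbert--Schmidt operator, and 2 gives the composition law. If $\Sigma_0$ is empty, $U_M$ has rank at most one. Otherwise cutting off a collar of $\Sigma_0$ writes $U_M$ as a product of two Hilbert--Schmidt operators, so it is trace class. The trace of such a product is the integral of the product of the two kernels, and 2 identifies it with the closed amplitude. This proves 3.

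Replacing $g$ by $\bar g$ conjugates every ingredient of $Z_M(0)$, and reversing the cobordism transposes the kernel. This proves 4.

In case 5, $Z_M^0[F]$ is $e^{-\Lambda(M)/2}$ times the expectation of $F$ for the real free field. The proof of Theorem \ref{thmV}, with no bent modes, is then Nelson's construction of the measure. \qed

\medskip
Kontsevich and Segal also form the direct limit $\check E_\Sigma$ of the spaces just before $\Sigma$, and the inverse limit $\hat E_\Sigma$ of the spaces just after it. Their non-degeneracy condition asks that the two maps $\check E_\Sigma\to E_\Sigma\to\hat E_\Sigma$ be injective with dense range. Consider a cylinder $S^1\times I$ with an allowable metric, where $I$ is an open interval containing $0$. Let $U(t,s)$ be the operator of $S^1\times[s,t]$.

\begin{theorem}\label{thmND}
(i) For every surface, the vectors $Z_M(J)$ span a dense subspace of $E_{\partial M}$.

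(ii) The operators $U(t,0)$, $t>0$, have no common kernel. The union of the ranges of the $U(0,s)$, $s<0$, is dense.

(iii) If the metric is real-analytic, every $U(t,s)$ is injective with dense range.
\end{theorem}

\prf For the free amplitudes, (i) holds for the following reason. Sources are dense in $H^1(M)'$ by the Hahn--Banach theorem. By continuity, the closed span of the $Z^0_M(J)$ thus contains the amplitudes with $J$ carried by $\partial M$. These are $e^{i\varphi(J)}Z^0_M(0)$, and they span a dense subspace since $Z^0_M(0)\ne0$ almost everywhere.

Let $E'$ be the closed span of the $Z_M(J)$. For $|\arg\lambda|\le\theta$ put $Z^\lambda(J)=\lim Z_M^0[e^{i\phi(J)-\lambda V_\epsilon}]$. By Theorem \ref{thmV} and \eqref{key}, this limit exists, is holomorphic inside the sector, and tends to $Z^0_M(J)$ as $\lambda\to0$. For $F\in\cF$ with measure $\nu$, \eqref{two} and dominated convergence give
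\[
\lim_{\epsilon\to0}Z^0_M[Fe^{-V_\epsilon}]=\int Z_M(J)\,d\nu(J)\in E' .
\]
Take $F=e^{i\phi(J)-(\lambda-1)V_{\epsilon'}}$ with $\lambda>1$, and let $\epsilon'\to0$. This shows that $Z^\lambda(J)\in E'$. By analyticity the same holds for all $\lambda>0$, hence for $\lambda=0$. This proves (i).

Suppose that $U(t,0)v=0$ for all $t>0$, and let $M=S^1\times[0,t_0]$. Every source in $M$ vanishes on a collar of $S^1\times\{0\}$. By gluing, the operator with kernel $Z_M(J)$ therefore kills $v$. By (i), $v=0$. The second statement of (ii) is the transpose of the first for the reversed cylinder.

In case (iii), pull the metric back by the affine map of $[0,1]$ onto $[s,t]$. The resulting family extends holomorphically to nearby complex $t$ and remains allowable there. So $t\mapsto U(t,s)$ is real-analytic for $t>s$. If $U(t_0,s)v=0$, gluing gives $U(t,s)v=0$ for $t>t_0$, hence for all $t>s$. Then $v=0$ by (ii). The transpose is injective for the same reason. \qed

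\medskip
By (ii), for every smooth germ the first of the two maps has dense range and the second is injective. By (iii), the whole condition holds for real-analytic germs.

\medskip\noindent
{\bf Acknowledgments} Besides \cite{Ri}, this note borrows the following ideas. Bent contours for finitely many imaginary Gaussian variables appear in \cite{LR}. The weight $W$ is a complex analog of Ramer's density \cite{Ra}. Localized modes in constructive theory go back to Battle and Federbush \cite{BF}. The state spaces and the form of the free amplitudes follow \cite{Pi,GKRV,Lin}. The Appendix adapts the Riccati method of \cite{LU} and the large mass argument of \cite{BFK}.

\section{Appendix: Proof of Lemma \ref{lemfree}}

\subsection{The Dirichlet-to-Neumann form}

We use a standard consequence of the Calder\'on construction \cite[Chapter XX]{Ho}. For a uniquely solvable elliptic Dirichlet problem of second order, the Dirichlet-to-Neumann operator is a classical pseudodifferential operator of order one. It depends smoothly on the coefficients, and its blocks between different boundary components are smoothing.

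Near one boundary circle take coordinates $x_1\in S^1$, $x_2\ge0$, and write $\partial=\partial/\partial x_1$. Let $D=D(x_2)$ be the diagonal block for the surface from which the collar of width $x_2$ has been removed. A solution which vanishes on the other circles satisfies $Du=-(A_{12}\partial u+A_{22}\partial_2u)$. Insert this in the equation ${\rm div}A\nabla u=m^2\omega u$ and use $\det A=1$. With $a=1/A_{22}$ and $b=A_{12}/A_{22}$ the result is
\[
\partial_2D=D\,a\,D+\partial\,a\,\partial+D\,b\,\partial-\partial\,b\,D-m^2\omega .
\]
The terms of order two show that the principal symbol of $D$ has square $k^2$. By coercivity it is $|k|$.

Write $D=|\partial|+D_1$, with $D_1$ of order zero. The sign of the frequency commutes with smooth multiplications up to smoothing operators. So the first four terms on the right cancel, up to a smoothing operator, when $D$ is replaced by $|\partial|$. The only remaining term of order one has symbol $2a|k|$ times the symbol of order zero of $D_1$. This symbol must vanish, so $D_1$ has order $-1$, and so has $D_M-D_0$.

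As a form on $H^{1/2}$, $D_M-D_0$ is thus represented by an operator of order $-2$ on a union of circles. Such an operator is trace class, with trace norm locally bounded in $g$. It is holomorphic in operator norm by the Lax--Milgram construction of $H$, hence also in trace norm.

\subsection{The normalization}

Replace $m^2$ by a variable $s\ge m^2$, and let $L_M=-\omega^{-1}{\rm div}A\nabla$ with Dirichlet conditions. Since $\Re(A(k,k)+s\omega)\ge(|k|^2+s)/K$, the problem $L_M+s$ is invertible and elliptic with parameter $s$. The resolvent expansion of Seeley \cite{Se,Gr} then gives, as $s\to\infty$,
\[
\Tr(L_M+s)^{-2}=a_0s^{-1}+a_1s^{-3/2}+a_2s^{-2}+O(s^{-5/2}),
\]
uniformly on compact families of metrics. Let $\Lambda_M(s)$ be the unique function with
\begin{equation}\label{asy}
\Lambda_M''=-\Tr(L_M+s)^{-2},\qquad \Lambda_M=-a_0s(\log s-1)+4a_1s^{1/2}+a_2\log s+o(1).
\end{equation}
Put $\Lambda(M)=\Lambda_M(m^2)$. It is holomorphic in $g$ because the expansion is uniform.

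For $M=M_1\cup_\Sigma M_2$ let $f_M(s)=\log\det(B(s)/2D_0)$. Let $H$ now extend data on $\Sigma$ to solutions on both sides which vanish on $\partial M$. It is bounded from $H^{-1/2}$ to $L^2$, hence Hilbert--Schmidt from $H^{1/2}$ to $L^2$. We have $B'=H^T\omega H$. The $Q_M$-orthogonal splitting of $H^1_0(M)$ into $H_0^1(M_1)\oplus H_0^1(M_2)$ and the range of $H$ gives
\[
(L_M+s)^{-1}-(L_{M_1\sqcup M_2}+s)^{-1}=HB^{-1}H^T\omega .
\]
The trace of the right hand side is $f_M'$. Differentiating once more shows that
\[
\kappa_M(s):=f_M-\Lambda_M+\Lambda_{M_1}+\Lambda_{M_2}
\]
is affine in $s$. It remains to show that it is local.

Let $N\subset M$ be a union of disjoint annuli around the components of $\Sigma$. Let $\chi$ be smooth, equal to $1$ near $\Sigma$, and supported inside $N$. Let $u$ extend $\varphi$ in $M$, and let $u'$ extend $\varphi'$ in $N$. Then
\[
(B_M-B_N)(\varphi,\varphi')=Q_M(u,\chi u')-Q_N(\chi u,u')=\int A\nabla\chi\cdot(u'\nabla u-u\nabla u').
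\]
The support of $\nabla\chi$ is at positive distance from $\Sigma$. Use the energy estimate with an exponential weight of slope $\sqrt s/K$, and then interior regularity. This shows that near this support the maps $\varphi\mapsto u$ and $\varphi'\mapsto u'$, from $H^{1/2}$ to $H^3$, have norms $O(e^{-\sqrt s/K})$. The same bound follows for their Hilbert--Schmidt norms into $H^1$, hence for the trace norm of $B_M-B_N$. The real parts of $B_M$ and $B_N$ are coercive uniformly in $s$, so $f_M-f_N\to0$.

By \eqref{asy}, the affine function $\kappa_M-\kappa_N$ is therefore a combination of $s(\log s-1)$, $s^{1/2}$ and $\log s$, up to $o(1)$. It must vanish. Thus $\kappa(\Sigma):=\kappa_N(m^2)$ depends only on the germ along $\Sigma$, is additive over its components, and satisfies \eqref{bfk}. Holomorphy and the stated symmetries follow from the definitions. \qed

\end{document}
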